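\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\colim}{colim}
\newcommand{\sm}{\wedge}
\newcommand{\stable}[1]{\operatorname{Stable}(#1)}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\U}{\mathbb U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
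\newcommand{\fn}{\mathfrak n}

\begin{document}

\title{The telescope conjecture for $BP_*BP$-comodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $E_2$-term of the Adams--Novikov spectral sequence is the homotopy of the unit in Hovey's stable category $\stable{BP_*BP}$. We prove that this category satisfies the telescope conjecture in its strong form: at every prime, every smashing localization is finite. The same is true of $\stable{MU_*MU}$. It follows that every smashing localization of $BP$-synthetic spectra agrees with a finite localization modulo $\tau$. Thus the failure of the telescope conjecture for spectra has no counterpart on the $E_2$-term.
\end{abstract}

\maketitle

\section*{Introduction}

A localization of the stable homotopy category is \emph{smashing} if it is given by smashing with the localized sphere, and \emph{finite} if its acyclic objects are built from acyclic finite spectra. Finite localizations are smashing. The converse, which goes back to Bousfield~\cite{Bou} and Ravenel~\cite{Rav84}, is the telescope conjecture. Burklund, Hahn, Levy and Schlank have shown that it is false~\cite{BHLS}. The question makes sense in any stable homotopy category. The answer is positive for the derived category of a Noetherian ring~\cite{Nee} and the stable module category of a finite group scheme~\cite{BIKP}, and negative for some non-Noetherian rings~\cite{Kel}.

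Ravenel's conjectures grew out of calculations of $\Ext$ over $BP_*BP$. Hovey~\cite{Hov} built a stable homotopy category $\stable{BP_*BP}$ in which these $\Ext$ groups are the homotopy groups, and it is natural to ask whether the conjecture holds there. The goal of this paper is to show that it does: \emph{for every prime $p$, every smashing localization of $\stable{BP_*BP}$ is finite} (Theorem~\ref{thm-main}). Smashing localizations therefore correspond bijectively to thick subcategories of compact objects. We deduce the same statement for $MU_*MU$. We also deduce that, in synthetic spectra, the difference between a smashing localization and its finite approximation is always an ordinary spectrum.

Earlier work on this question concerns the localizations that invert the $v_n$. These were studied by Hovey~\cite{HovChrom} and by Barthel and Heard~\cite{BH}, who proved a variant of the telescope conjecture comparing $K(n)_*$ with $v_n^{-1}BP_*/I_n$. But the $v_n$ account only for the periodicity in filtration $0$. The class $\alpha_1$ at $p=2$~\cite{AM} and the class $\beta_1$ at odd primes are not nilpotent. At infinite height one meets the cohomology of the Steenrod algebra, whose spectrum is infinite-dimensional~\cite{Pal99,Pal26,Lit}. Nilpotence and thick subcategory theorems would not settle the matter, since spectra have both. What is needed is a form of the Krull intersection theorem. A map killed by a smashing localization factors through arbitrarily high smash powers of other such maps, and we must use this to make it vanish.

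Our plan is as follows. In Section~\ref{sec-smashing} we reduce the conjecture to a statement near each point of the category, and show that it descends along certain infinite extensions, which we call tame. In Sections~\ref{sec-quotients} and~\ref{sec-tame} we show that near a typical point of infinite height there is a tame extension on which all the $v_n$ and $t_n$ have a fixed power equal to zero. The resulting Hopf algebroid is still not Noetherian, but each generator interacts with only a bounded number of its neighbors. In Section~\ref{sec-infinitesimal} we cut it into a finite part and a tail. The cut costs a smash power whose exponent does not depend on where it is made, and this uniformity is the heart of the proof. Section~\ref{sec-main} treats the remaining points and assembles the theorem.

We should note that we do not classify the thick subcategories, and do not need to. Several ingredients have close precedents. Our points are a version of Balmer's homological primes~\cite{Bal20}, and Hrbek~\cite{Hrb} has given a criterion for the telescope conjecture in terms of these, under hypotheses that we do not assume. Tame descent is modeled on descent along compact algebras~\cite{BCH}. The nilpotence statements of Section~\ref{subsec-points} are essentially those of Palmieri~\cite{Pal99,Pal26}; we prove them in the form we use.

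\section{Smashing localizations}\label{sec-smashing}

In this section $\T$ is a presentably symmetric monoidal stable $\infty$-category, generated by its compact objects, in which the compact objects are the dualizable ones. We write $\sm$ for the product and $S$ for the unit. A smashing localization is an idempotent commutative algebra $L$, and $C$ always denotes the fiber of $S\to L$. We say that $\T$ \emph{satisfies the telescope conjecture} if every $L$ is finite. This property passes to finite localizations of $\T$.

For compact $z$, we write $\T[z^{-1}]$ for the finite localization that kills the ideal generated by $z$, and $S[z^{-1}]$ for its unit. For a class $s\in\pi_*S$ of even degree we have the cofiber $S/s$, on which $s^2$ acts as zero, and the telescope $S[1/s]$. For a finitely generated ideal $\fq$, we write $S/\fq$ for the Koszul object on a set of generators. Thick ideals are closed under smashing with arbitrary objects.

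\subsection{Acyclic maps and points}

A map $f\colon u\to S$ is \emph{acyclic} if $u$ is compact and $f$ factors through $C$.

\begin{lemma}\label{lem-acyclic}
\begin{enumerate}
\item[(a)] For every $c$, each acyclic map factors through $g^{\sm c}$ for some acyclic $g$.
\item[(b)] If $f\sm w=0$ for all acyclic $f$, then $C\sm w=0$.
\item[(c)] If $w$ is in the thick ideal generated by $w'$, there is a $c$ such that $g\sm w'\sm w''=0$ implies $g^{\sm c}\sm w\sm w''=0$, for every map $g$ to the unit and every $w''$. The same $c$ works after any base change.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $C=\colim u_i$ with $u_i$ compact. Then $C=C^{\sm c}=\colim u_i^{\sm c}$, giving~(a). In~(b) the map $C\sm w\to w$ is phantom. It stays phantom after smashing with $C$, when it becomes an isomorphism. For~(c), the objects $w$ admitting such a $c$ form a thick ideal, since exponents add in cofiber sequences.
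\end{proof}

By a ring we mean a monoid in the homotopy category. A \emph{point} of $\T$ is a maximal class $\F$ of nonzero rings that is closed under smash products. Bousfield classes form a set~\cite{IK}, so any class of rings whose finite smash products are nonzero lies in a point. A ring $R$ is outside $\F$ exactly when $R\sm R'=0$ for some $R'\in\F$. The following facts are immediate from this and the compactness of $S$.

A ring that maps to a member of $\F$ is in $\F$, and so is a filtered colimit of algebras in $\F$. If $R\in\F$ is a commutative algebra, then $\F$ lifts to a point of the category of $R$-modules, all of whose rings lie in $\F$. Exactly one of $S[1/s]$ and $\End(S/s)$ is in $\F$. In the second case we say that $s$ \emph{vanishes} at $\F$, and such classes generate a homogeneous prime ideal. Finally, the compact $z$ with $\End(z)\notin\F$ form a prime $\cP(\F)$ in the sense of~\cite{Bal05}. For a prime $\cP$ we write $\T_\cP$ for the localization killing $\cP$, with unit $S_\cP$. In $\T_\cP$ a smash product of nonzero compact objects is nonzero.

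\subsection{A criterion for finiteness}

Call a prime $\cP$ \emph{live} if it is $\cP(\F)$ for some point $\F$ containing $L$. Equivalently, $L\sm S_\cP\sm z\ne0$ for all compact $z\notin\cP$; that is, $\T_\cP$ has no nonzero compact $L$-acyclic object. Let $L^f$ be the finite localization that kills the compact $L$-acyclic objects. Then $L$ is finite if and only if $C\sm L^f=0$.

\begin{lemma}\label{lem-live}
Suppose that for every live $\cP$ there is a compact $y\notin\cP$ with $C\sm y\sm S_\cP=0$. Then every prime of $L^f\T$ is live. Hence no finite localization of $L^f\T$ has a nonzero compact $L$-acyclic object.
\end{lemma}

\begin{proof}
We first show that if $\cP\subseteq\cQ$ and $\cP$ is live, then so is $\cQ$. Suppose not. A union of a chain of live primes is live, so we can take $\cP$ maximal among the live primes inside $\cQ$. Choose $y$ as in the hypothesis. Then $y\in\cQ$, as otherwise $\cQ$ would be live. Work in $\T_\cP$. If the rings $L\sm S[y^{-1}]\sm\End(z)$ were nonzero for all $z\notin\cQ$, they would lie in a point, whose prime would be live, inside $\cQ$, and larger than $\cP$. So $L\sm z[y^{-1}]=0$ for some $z\notin\cQ$. Since also $C\sm y=0$, the composite
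\[
C\sm z\to z\to z[y^{-1}]
\]
is an isomorphism. Thus $z[y^{-1}]$ is compact. It is nonzero at $\cQ$ and is killed by $y$, which is impossible in $\T_\cP$.

Now if $\cQ$ is not live, no prime inside it is live. So the rings $L\sm\End(z)$ with $z\notin\cQ$ lie in no point, and one of them is zero. Hence $\cQ$ is not a prime of $L^f\T$.
\end{proof}

\begin{proposition}\label{prop-criterion}
Suppose that for every point $\F$ containing $L$ there are compact objects $z\in\cP(\F)$ and $y\notin\cP(\F)$ with the following property: $C\sm y$ vanishes in every finite localization of $\T[z^{-1}]$ that has no nonzero compact $L$-acyclic object. Then $L$ is finite.
\end{proposition}

\begin{proof}
Lemma~\ref{lem-live} applies. So every prime of $L^f\T$ lies in a set $\{\cP: z\in\cP,\ y\notin\cP\}$ with $C\sm y[z^{-1}]=0$ in $L^f\T$. Finitely many of these sets cover, since the constructible topology is compact. Let $u_1,\dots,u_n$ be the objects $y$ and $z$ that occur. Let $W$ be a smash product of $n$ factors, the $i$th being $\End(u_i)$ or $S[u_i^{-1}]$. In $L^f\T$, either $W=0$, or $W$ lies in a point and so has factors $\End(y)$ and $S[z^{-1}]$ for one of our pairs. Thus $C\sm W=0$ for all $W$, and so $C=0$ in $L^f\T$.
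\end{proof}

We will verify the hypothesis by descent.

\begin{definition}
Let $y$ be compact. A commutative algebra $R$ is \emph{$y$-tame} if it is a sequential colimit of commutative algebras $R_n$, each of which has a module $Y_n$ that is compact in $\T$ and has $y$ as a retract in $\T$.
\end{definition}

Tameness is preserved by finite localization.

\begin{lemma}\label{lem-tame}
Suppose $R$ is $y$-tame and $R$-modules satisfy the telescope conjecture. If $\T$ has no nonzero compact $L$-acyclic object, then $C\sm y=0$.
\end{lemma}

\begin{proof}
Let $f$ be acyclic. Then $R\sm f$ factors through a compact $L$-acyclic $R$-module $z$. For large $n$, the module $z$ comes from a compact $R_n$-module $z_n$, the map $R_n\sm f$ factors through $z_n$, and the ring $L\sm\End(z_n)$ is zero. The object $z_n\sm_{R_n}Y_n$ is compact in $\T$ and $L$-acyclic, so it is zero. Hence $f\sm Y_n=0$. Now use Lemma~\ref{lem-acyclic}(b).
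\end{proof}

\subsection{Extension of scalars}

Suppose $\T$ is linear over a field $k_0$, possibly with an internal grading. Let $H$ be a homogeneous subalgebra of the even part of $\pi_*S$. Let $\chi\colon H\to k$ be a map to an algebraically closed extension of $k_0$, and let $\fp$ be the prime generated by the homogeneous elements that $\chi$ kills. Write $\T_k$ for the result of extending scalars and forgetting the internal grading, and $\fp'\subset H\otimes k$ for the prime similarly defined there. Let $H_0\subseteq H$ be a finitely generated homogeneous subalgebra containing a class $b\notin\fp$ of cohomological degree $2$. Put $\fq=\fp\cap H_0$ and $\fq'=\fp'\cap(H_0\otimes k)$.

\begin{lemma}\label{lem-scalars}
If $w\in\T$ and $(w\sm S/\fq')_{\fp'}=0$ in $\T_k$, then $(w\sm S/\fq)_\fp=0$.
\end{lemma}

\begin{proof}
Using $b$, we can work in cohomological degree $0$. Choose homogeneous $\xi_1,\dots,\xi_d\in(H_0)_\fq$ lifting a transcendence basis of the graded residue field. They generate a graded subfield $\Lambda$, over which the residue field is finite. So $\fq'$ is minimal over $\fq$ and the $\xi_i-\chi(\xi_i)$. The hypothesis therefore says that $w\sm S/\fq\sm S/(\xi_i-\chi(\xi_i))_i$ vanishes at $\fp'$.

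Let $N$ be the module of graded maps from a compact object to $(w\sm S/\fq)_\fp$. It is free over $\Lambda$, so the $\xi_i-\chi(\xi_i)$ form a regular sequence on $N\otimes k$, with quotient $N\otimes_\Lambda k$. Thus $(N\otimes_\Lambda k)_{\fp'}=0$. But $N\mapsto(N\otimes_\Lambda k)_{\fp'}$ is exact on graded $H_\fp$-modules and does not kill the residue field. So $N=0$.
\end{proof}

\section{Quotient Hopf algebroids}\label{sec-quotients}

Now let $\T=\stable{BP_*BP}$, regarded as an $\infty$-category. The part of an idempotent algebra $L$ in odd internal degrees is both $L$-local and $L$-acyclic, so we consider only evenly graded comodules.

Over the connected graded Hopf algebroids $(B,\Sigma)$ below, every dualizable comodule is filtered by shifts of $B$. So these shifts generate $\stable\Sigma$~\cite[Section~6]{Hov}. If $\Sigma$ is a quotient of $BP_*BP$, it follows that $\stable\Sigma$ is the category of modules over a commutative algebra in $\T$, namely the image of $B$ under the right adjoint of base change~\cite[Proposition~5.29]{MNN}. We call it \emph{the algebra of $\Sigma$}.

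We write $P$ for the group scheme with coordinate ring $BP_*BP/I_\infty=\Fp[t_1,t_2,\dots]$. Its points are the series $1+\sum t_iF^i$, where $Fa=a^pF$.

\subsection{Killing a primitive}

Suppose $pB=0$ and $t\in\Sigma$ is primitive. It defines classes $h(t)\in\Ext^1$ and $b(t)=\beta P^0h(t)\in\Ext^2$, using the Steenrod operations of~\cite{May}; for $p=2$ we put $b(t)=h(t)^2$. Let $R_t=B[a]$ be the pullback of $\cO(\Ga)$ along $t$. If $\Sigma$ is free over a polynomial ring $B[t]$, then $R_t$-modules form $\stable{\Sigma/(t)}$. If instead $t^p=0$ and $\Sigma$ is free over $B[t]/(t^p)$, the algebra for $\Sigma/(t)$ is the pullback of $\cO(\alpha_p)$. It is compact, and $S/b(t)$ is in the thick subcategory generated by its shifts.

\begin{lemma}\label{lem-primitive}
\begin{enumerate}
\item[(a)] If $h(t)\sm Y=0$, then $Y$ admits an $R_t$-module structure.
\item[(b)] If $b(t^{p^i})$ vanishes at $\F$ for all $i\ge0$, then $R_t\in\F$.
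\end{enumerate}
\end{lemma}

\begin{proof}
The cofiber of $h(t)$ is $B\{1,a\}$. The free associative algebra on the pointed object $B\{1,a\}$ is $R_t$, as one sees by comparing the James filtration with the degree in $a$. If $h(t)\sm Y=0$, the unit of $\End(Y)$ extends over $B\{1,a\}$, and so to an algebra map from $R_t$. This proves~(a).

For~(b), suppose $R\sm R_t=0$ with $R\in\F$. Then the unit of $R$ dies in $R\sm B\{1,\dots,a^d\}$ for some $d$. Let $f$ be the fiber map of $S\to B\{1,\dots,a^d\}$. The unit of $R$ lifts through $R\sm f$, and hence through $R\sm f^{\sm N}$ for all $N$. Choose $s$ with $p^{s+1}>d$, and let $z=S/(b(t),\dots,b(t^{p^s}))$. It suffices to show that $f^{\sm N}\sm z=0$ for large $N$, for then $R\sm z=0$. We can check this over $\Ga$, graded by $|t|=1$. There $H^N(\Ga;\End z)$ lies in degrees at least $Np^{s+1}$ minus a constant, while $f^{\sm N}$ has cohomological degree $N$ and a source with cells in degrees at most $Nd$.
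\end{proof}

\subsection{Two relations}\label{subsec-relations}

Fix $j\ge1$ and $l\ge0$. Put $K=j+l+1$, and let $K\le m\le\infty$. For $j<n\le\infty$, let $\Sigma_n$ be the quotient of $BP_*BP$ by
\[
p,v_1,\dots,v_m;\qquad t_i^{p^l}\ (i<j);\qquad t_j^{p^{l+1}};\qquad t_i^{p^K},\ v_i^{p^K}\ (i<n).
\]
The next lemma shows inductively that $\Sigma_n$ is a Hopf algebroid. The element $t_j^{p^l}$ is primitive in it, and we put $b=b(t_j^{p^l})$. The first relation below appears for the Steenrod algebra in~\cite[Section~2]{Pal26}.

\begin{lemma}\label{lem-relations}
In $\Sigma_n$, the element $t_n^{p^K}$ is primitive, $v_n^{p^K}$ is invariant, and
\[
b\cdot h(t_n^{p^K})=0,\qquad b\cdot v_n^{p^K}=0.
\]
\end{lemma}

\begin{proof}
We use the formal sum formulas for $\Delta$ and $\eta_R$ in~\cite[Section~4.3]{Rav86}, with the common term $1\otimes1$ canceled. Modulo $(p,\dots,v_m)$, the nonlinear terms of the formal group law have degree at least $p^{m+1}\ge2p^K$. The summands of index less than $n$ have zero $p^K$th power. So for $c\le n+m$ the formal sums are ordinary sums:
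\begin{equation}\label{eq-additive}
\Delta t_c=\sum_i t_i\otimes t_{c-i}^{p^i},\qquad
\sum_i t_i\,\eta_R(v_{c-i})^{p^i}=\sum_i v_it_{c-i}^{p^i}.
\end{equation}
Take $c=n$ and raise to the power $p^{K-1}$. We find that $t=t_n^{p^{K-1}}$ is primitive and $v=v_n^{p^{K-1}}$ is invariant. Now take $c=n+j$ and raise to the power $p^l$. Apart from the extreme terms, only $i=j$ contributes, so
\[
h(t_j^{p^l})\,h(t)=0,\qquad h(t_j^{p^l})\,v=0.
\]
Apply $\beta P^0$, or $Sq^1$ if $p=2$. Since $P^0h(t_j^{p^l})=h(t_j^{p^{l+1}})=0$, the Cartan formula gives the result.
\end{proof}

\subsection{Points of infinite height}\label{subsec-points}

Let $P(j,l)\subset P$ be the normal subgroup on which $t_i^{p^{l+1}}=0$ for all $i$ and $t_i^{p^l}=0$ for $i\le j$. Let $R(j,l)$ be its algebra, and let $R_1$ be the algebra of the trivial subgroup.

\begin{proposition}\label{prop-points}
Suppose the point $\F$ contains $BP_*/I_n$ for all $n$, but does not contain $R_1$. Then there are $j\ge1$ and $l\ge0$ with $R(j-1,l)\in\F$ and $R(j,l)\notin\F$.
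\end{proposition}

We need a lemma, whose proof follows an idea of Serre~\cite{Ser}; compare~\cite{SFB2}. Let $P_{\ge j}$ be the subgroup $t_1=\dots=t_{j-1}=0$, and write $H^*(G)$ for the cohomology of a group scheme $G$.

\begin{lemma}\label{lem-tails}
At any point of $\stable{\cO(P_{\ge j})}$, the class $b(t_j^{p^a})$ vanishes for all large $a$.
\end{lemma}

\begin{proof}
For $p=2$, the coproduct of $t_{2j}$ gives $h(t_j^{2^a})h(t_j^{2^{a+j}})=0$. If the first factor is invertible, Lemma~\ref{lem-primitive}(a) lifts the point to the subgroup $t_j^{2^{a+j}}=0$, and we are done.

Let $p$ be odd, and let $G$ be the quotient of $P_{\ge j}$ with coordinates $t_j,\dots,t_{pj}$. We claim that $b=b(t_j^{p^a})$ is nilpotent in $H^*(G)$ for $a\ge pj$. Suppose not. Among all closed subgroups $H\subseteq G_k$, over all algebraically closed fields $k$, on which $b$ is not nilpotent, choose one of least dimension, and then with $H/H^0_{\mathrm{red}}$ of least order. Choose a point containing $S[1/b]$. After enlarging $k$, its prime is given by a map $\chi\colon H^{\mathrm{ev}}(H)\to k$. On $M=\Hom(H,\Ga)$ define linear forms
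\[
\xi_a(t)=\chi\bigl(b(t^{p^a})\bigr)^{1/p^{a+1}}.
\]
These have no common kernel. Indeed, if all of them kill $t$, then Lemma~\ref{lem-scalars} provides a point at which $b$ is invertible and all $b(t^{p^a})$ vanish. By Lemma~\ref{lem-primitive}(b), $b$ is not nilpotent on $\ker t$, so $t=0$ by minimality.

Let $\Phi$ be the intersection of the kernels of the elements of $M$. Then $H/\Phi$ is a subgroup of a vector group, so $H^2(H/\Phi)=\Lambda^2M\oplus b(M)$. If $\Phi\ne1$, it has a nonzero $H$-invariant additive character. This transgresses to a nonzero class
\[
\omega+b(t_0)\in H^2(H/\Phi),\qquad \omega=\sum_i h(y_i)h(z_i),
\]
which dies in $H^2(H)$. For $r\ge1$, apply $\beta P^0$, then $P^1,\dots,P^{p^{r-2}}$, and then $\beta P^{p^{r-1}}$. We obtain
\[
\sum_i\bigl(b(y_i)^{p^r}b(z_i^{p^r})-b(z_i)^{p^r}b(y_i^{p^r})\bigr)=0
\]
in $H^*(H)$. Applying $(P^0)^a$ and $\chi$ gives $\omega(\xi_a,\xi_{a+r})=0$, so $\omega=0$. Then $b(t_0)=0$ in $H^*(H)$, so all $\xi_a(t_0)=0$ and $t_0=0$. This contradiction shows that $\Phi=1$.

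Hence $H$ is killed by $p$. The coefficient of $F^{pj}$ in $g^p=1+(g-1)^p$ is $t_j^N$, where $N=1+p^j+\dots+p^{(p-1)j}$. So $t_j^{p^{pj}}=0$ on $H$, and $b$ is zero on $H$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-points}]
Passing to the colimit, we can lift $\F$ to $P$. Since $R_1\notin\F$, there is a largest $j$ such that it lifts to $P_{\ge j}$. By Lemmas~\ref{lem-primitive}(b) and~\ref{lem-tails}, there is a largest $l$ such that $b(t_j^{p^l})$ does not vanish at this lift, and we can lift further to the subgroup $t_j^{p^{l+1}}=0$. Lemmas~\ref{lem-relations} and~\ref{lem-primitive}(a) now let us impose $t_n^{p^K}=0$ for each $n>j$ in turn. So $R(0,K-1)\in\F$.

Now choose $l$ afresh, as the least integer with $R(0,l)\in\F$. The colimit of the $R(j,l)$ is $R(0,l-1)$, or $R_1$ if $l=0$. It is not in $\F$, so there is a least $j$ with $R(j,l)\notin\F$.
\end{proof}

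\section{Tame covers}\label{sec-tame}

Fix $\F$, $j$ and $l$ as in Proposition~\ref{prop-points}, and let $m=\max(K,2j)$. Write $R_n$, for $j<n\le\infty$, for the algebra of the Hopf algebroid $\Sigma_n$ of Section~\ref{subsec-relations}. The object of this section is to prove the following proposition.

\begin{proposition}\label{prop-tame}
There are compact objects $z\in\cP(\F)$ and $y\notin\cP(\F)$ such that $R_\infty[1/b]$ is $y$-tame in $\T[z^{-1}]$.
\end{proposition}

We work with modules over the compact algebra $A=BP_*/(p,\dots,v_m)$. The bimodule $A\sm A$ has a finite filtration by shifts of $A$. So for $A$-modules $M$ and $M'$, an object kills $M\sm M'$ if and only if it kills $M\sm_AM'$. In particular, a compact $A$-module lies in $\cP(\F)$ exactly when its restriction to $P(j-1,l)$ is killed by a ring in $\F$. The class $b$ acts invertibly on $R\sm R(j-1,l)$ for some $R\in\F$, because $R(j,l)\notin\F$.

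\subsection{The first $j$ generators}

Lemma~\ref{lem-relations} says nothing about $t_1,\dots,t_j$. To handle them we use the universal classes
\[
e_r\in H^{2\nu}(GL_N;\mathfrak{gl}_N^{(r)}),\qquad \nu=p^{r-1},
\]
of Friedlander and Suslin~\cite{FS}. For $a\ne c$, the restriction of $e_r$ along the map $\alpha_p\to GL_N$, $\epsilon\mapsto1+\epsilon E_{ac}$, is a nonzero multiple of $b(\epsilon)^\nu\otimes E_{ac}$~\cite[Section~4]{SFB1}.

For $\kappa\ge0$, let $M_\kappa$ be the free comodule over $A$ with coaction matrix $(t_{c-a}^{p^{\kappa+a}})_{0\le a\le c\le j}$. Its first basis vector is a map $S\to M_\kappa$.

\begin{lemma}\label{lem-low}
There are $\kappa>l$, a compact $z\in\cP(\F)$, and a nonzero finite free comodule $y_0$ over $A$, trivial on $P(j-1,l)$, such that $y_0\to y_0\sm_AM_\kappa$ is split monic in $\T[z^{-1}]$ as a map of $A$-modules.
\end{lemma}

\begin{proof}
Let $\U\subset GL_{2j+1}$ be the upper unitriangular group, with rows and columns numbered from $0$. Since $m\ge2j$, the matrix $(t_{c-a}^{p^{l+a}})$ maps the groupoid of $BP_*BP/(p,\dots,v_m)$ to $\U$. This is compatible with the grading given by a cocharacter $\Gm$ of the diagonal torus. Let $N\subset\U$ be the normal subgroup with entries in the positions $(0,c)$, $c\ge j$. Let $\fn\subset\fu$ be the Lie algebras. Note that $P(j-1,l)$ maps into the Frobenius kernel $N_{(1)}$.

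Restrict $e_r$ to the Borel subgroup, whose cohomology is computed by the torus-invariant cochains of $\U$. No weight of $\mathfrak{gl}/\fu$ is a nonempty sum of positive roots, so $e_r$ lifts to a class $e$ with coefficients in $\fu^{(r)}$. A sum of positive roots that includes a root of $\fn$ is not a multiple of a root outside $\fn$. So the image $\bar e$ of $e$ in $(\fu/\fn)^{(r)}$ is inflated from $\bar\U=\U/N$.

Embed $\bar\U\rtimes\Gm$ in a general linear group, and let $y_0$ be the restriction of its $s$th Steinberg module. This is injective over $\bar\U_{(s)}$~\cite[II.10.2]{Jan}. So $\bar e\otimes y_0$ lies in the degree zero part of
\[
H^{2\nu}\bigl(\bar\U/\bar\U_{(s)};\ \Hom(y_0,y_0\otimes(\fu/\fn)^{(r)})^{\bar\U_{(s)}}\bigr).
\]
Normalized $2\nu$-cochains of this group have degree at least $2\nu p^s$. The degrees of the coefficients are at most $Dp^r+D'$ in absolute value, where $D$ depends only on $j$ and $l$, and $D'$ only on $y_0$. Choose $s$ with $p^{s-1}\ge D$, and then $r$ large. Then $\bar e\otimes y_0=0$, so $e\otimes y_0$ lifts to a map
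\[
\lambda\colon y_0\to y_0\otimes\fn^{(r)}[2\nu].
\]

The $(0,j)$ entry gives a one-dimensional quotient of $\fn$. Composing $\lambda$ with the projection gives a graded self-map $\sigma$ of $y_0$. On $N_{(1)}$, the modules $y_0$ and $\fu^{(r)}$ are trivial, so $\sigma$ is the $(0,j)$ component of $e_r$. The roots of $N$ are linearly independent, so this component comes from the $(0,j)$ factor of $N_{(1)}$. Hence $\sigma$ restricts on $P(j-1,l)$ to a nonzero multiple of $b^\nu$. Its cofiber $z$ therefore lies in $\cP(\F)$.

In $\T[z^{-1}]$, the map $\lambda\sigma^{-1}$ splits the projection $y_0\otimes\fn^{(r)}\to y_0$. Up to a shift, $\fn^{(r)}$ pulls back to the dual of $M_\kappa$, where $\kappa=l+r+j$. Dualizing this factor gives the lemma.
\end{proof}

\subsection{The remaining generators}

\begin{proof}[Proof of Proposition~\ref{prop-tame}]
Take $\kappa$, $z$ and $y_0$ from Lemma~\ref{lem-low}, and work in $\T[z^{-1}]$. For $0\le i\le j$, let $A_i$ be the algebra obtained from $A$ by killing $t_1^{p^\kappa},\dots,t_i^{p^\kappa}$ in turn. Over $A_{i-1}$, the basis vectors numbered $0$ and $i$ span a subcomodule of $M_\kappa$, which is the cofiber of $h(t_i^{p^\kappa})$. So this class is zero on $A_{i-1}\sm_Ay_0$, which becomes an $A_i$-module by Lemma~\ref{lem-primitive}(a). If $Y$ is any $A_{i-1}$-module, then
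\[
y_0\sm_AY=(A_{i-1}\sm_Ay_0)\sm_{A_{i-1}}Y
\]
is an $A_i$-module. By induction, the $j$th smash power $Y$ of $y_0$ over $A$ is an $A_j$-module.

The algebra $R_{j+1}$ is the pullback of the coordinate ring of the group
\[
\bar P=\Spec\Fp[t_1^{p^l},\dots,t_{j-1}^{p^l},t_j^{p^{l+1}}].
\]
Let $H$ be the finite subgroup of $\bar P$ on which all $t_i^{p^\kappa}$ vanish. As an $A_j$-module, $R_{j+1}$ is the pullback of $\cO(H)$. So $Y'=R_{j+1}\sm_{A_j}Y$ is compact in $\T[z^{-1}]$. Since $\cO(\bar P)$ is cofree over $\cO(H)$, the object $R_{j+1}\sm_AY$ is a sum of shifts of $Y'$. It restricts on $P(j-1,l)$ to a nonzero sum of shifts of the unit. So $Y'$ is nonzero at $\cP(\F)$.

Let $R'$ be obtained from $R_{j+1}$ by killing $t_j^{p^l}$. Then $R'\sm_AR(j-1,l)$ is a sum of shifts of $R(j,l)$, so $R'\notin\F$. The $R'$-module $R'\sm_{R_{j+1}}Y'$ is compact in $\T[z^{-1}]$, so it vanishes at $\cP(\F)$. Hence $Y'/b$ does too. After enlarging $z$, we can assume that $Y'$ is an $R_{j+1}[1/b]$-module. After adding a suspension of $Y'$, we can assume that it is the image of a compact object $y$ of $\T$.

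Put $Y_{j+1}=Y'$, and suppose the $R_n[1/b]$-module $Y_n$ has been constructed. By Lemma~\ref{lem-relations}, both $h(t_n^{p^K})$ and $v_n^{p^K}$ act on it as zero. By Lemma~\ref{lem-primitive}(a), $Y_n$ is a module over the algebra that kills $t_n^{p^K}$. If $n\le m$, take $Y_{n+1}=Y_n$. If $n>m$, take $Y_{n+1}=Y_n/v_n^{p^K}$, whose underlying object is the sum of $Y_n$ and a shift of $Y_n$.
\end{proof}

\section{The infinitesimal Hopf algebroid}\label{sec-infinitesimal}

We keep $j$, $l$, $K$ and the finite number $m\ge K$. This section is devoted to the following theorem.

\begin{theorem}\label{thm-infinitesimal}
The category $\stable{\Sigma_\infty}[1/b]$ satisfies the telescope conjecture.
\end{theorem}

\subsection{One-parameter subgroups}

Let $G\subset P$ be defined by the relations on the $t_i$ in $\Sigma_\infty$. For $M\ge m$, let $V_M$ be the additive group of series $\sum_{n>M}a_nF^n$ with all $a_n^{p^K}=0$, and put $V=V_m$. By~\eqref{eq-additive}, $\Sigma_\infty$ presents the stack $X=[V/G]$, where $G$ acts by left multiplication. The subgroup $1+V_M$ of $G$ is isomorphic to $V_M$ and acts trivially on $V$. It is normal, and conjugation is again left multiplication. So $X$ is the limit of the finite stacks
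\[
X_M=\bigl[(V/V_M)\big/\bigl(G/(1+V_M)\bigr)\bigr].
\]

For such a quotient $[V/G]$, we write $\T([V/G])$ for the category of $\cO(V)$-modules in $\stable{\cO(G)}$, and $H^*([V/G])$ for the homotopy of its unit. Thus $\T(X)=\stable{\Sigma_\infty}$. Compact objects and maps between them are defined at some finite level $M$. Over an extension field we drop the internal grading. Direct images commute with flat pullback. This is the usual base change theorem on cohomologically bounded below complexes, and it extends by colimits.

Let $E=\Spec k[\epsilon]/(\epsilon^{p^K})\subset\Ga$, where $k$ is algebraically closed. Put $x_i=b(\epsilon^{p^{i-1}})$ and $x=x_K$, and let
\[
y=\bigl(S/(x_1,\dots,x_{K-1})\bigr)[1/x]\in\T(BE).
\]
Suppose $Q$ is an infinitesimal group scheme of height at most $K$. For $\varphi\colon E\to Q$ and $s\in H^{\mathrm{ev}}(Q)$, let $s(\varphi)$ be the value of $\varphi^*s$ at $x=1$, $x_1=\dots=x_{K-1}=0$. We use the following results.
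\begin{enumerate}
\item[(i)] The ring $H^{\mathrm{ev}}(Q)$ is finitely generated~\cite{FS}. Evaluation maps it to the coordinate ring of the scheme $\Hom(E,Q)$, with nilpotent kernel and with image containing all $p^K$th powers~\cite[Theorem~5.2]{SFB2}.
\item[(ii)] Away from the origin, thick ideals of compact objects of $\T(BQ)$ are classified by supports, and the localizing ideal generated by $(S/\fp)_\fp$ is minimal for each homogeneous prime $\fp$~\cite{BIKP}.
\end{enumerate}
We use~(ii) in the following form, for a finite quotient $[V_0/Q]$ in which $V_0$ has one point, fixed by $Q$.

\begin{lemma}\label{lem-finite}
Let $z\in\T([V_0/Q])$ and $u\in\T(BQ)$ be compact. Regard $u$ as an $\cO(V_0)$-module through the point. If the support of $u$ contains that of $z$ wherever a class $s$ of positive degree is nonzero, then $z[1/s]$ is in the thick ideal generated by $u$.
\end{lemma}

\begin{proof}
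Filtering $\cO(V_0)$ by powers of its maximal ideal puts $z$ in the thick ideal generated by $z\sm_{\cO(V_0)}k$. Apply~(ii) to this object.
\end{proof}

By~(i), the primes of $H^{\mathrm{ev}}(X)$ come from homomorphisms $\varphi\colon E\to G_k$. Suppose $b(\varphi)\ne0$. Let $\fp$ and $\fp'$ be the associated homogeneous primes over $\Fp$ and $k$, and let $\fp_M$ and $\fp'_M$ be their traces at level $M$.

Let $\pi\colon BE\to X_M$ be the induced map. On the kernel of $E\to G/(1+V_M)$, which is a proper subgroup, the object $S/(x_1,\dots,x_{K-1})$ has finite-dimensional cohomology. So its direct image in the category of the group is compact. That direct image is nonzero at $\fp'_M$. Also, inverting $x$ on this Koszul object is the same as inverting $b$. Lemma~\ref{lem-finite} therefore gives:
\begin{equation}\label{eq-push}
(S/\fp'_M)[1/b]\text{ is in the thick ideal generated by }\pi_*y.
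\end{equation}

Now fix a smashing localization $L$ of $\T(X)$ that inverts $b$. We use the same letters $L$ and $C$ for all pullbacks. Call $\varphi$ \emph{live} if $C\sm y=0$ on $BE$.

\begin{lemma}\label{lem-dead}
If $\varphi$ is not live, then $L\sm(S/\fp_M)[1/s]=0$ for some $M$ and some homogeneous $s\notin\fp$.
\end{lemma}

\begin{proof}
By minimality, $L\sm y=0$ on $BE$. Cohomology on $BE$ is the colimit of cohomology on the stacks $X\times_{X_M}BE$. So the unit of $L\sm\End(y)$ dies on one of them, where $\End(y)$ is formed before inverting $x$. By base change and~\eqref{eq-push}, we have $L\sm S/\fp'_M=0$. By Lemma~\ref{lem-scalars}, the ring $L\sm\End(S/\fp_M)$ vanishes at $\fp$, so its unit is killed by some $s\notin\fp$.
\end{proof}

\subsection{The scheme of cocycles}

Fix $\varphi$ with $b(\varphi)\ne0$. It gives an identification
\[
X'=X\times_{X_m}BE=[V/(V\rtimes E)],
\]
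where the normal subgroup $V$ acts trivially. Write $X'_M$ for the quotient by $V_M$. Write $\varphi(\epsilon)=\sum_\lambda\epsilon^\lambda D_\lambda$. Only the terms of degree less than $K$ in $F$ act on $V$, so we regard the $D_\lambda$ as polynomials in $F$. We have $D_0=1$.

Sections of $V\rtimes E\to E$ correspond to cocycles
\[
a(\epsilon)=\sum_{0<\lambda<p^K}\epsilon^\lambda A_\lambda,\qquad
A_\lambda=\sum_{n>m}A_{\lambda,n}F^n,\qquad
a(\epsilon+\delta)=a(\epsilon)+\varphi(\epsilon)a(\delta).
\]
Comparing coefficients of $\epsilon$ and $\delta$ turns the last condition into $\Theta A=0$, where $\Theta$ is a finite matrix over the skew polynomial ring $k[F]$. This ring is Euclidean on both sides, so $\Theta$ can be diagonalized. In the new coordinates each equation says that a series is killed by a power of $F$, up to a unit of $k[[F]]$.

Let $Z$ be the reduced scheme of cocycles. We conclude that
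\[
Z=\Spec k[\zeta_{i,n}:1\le i\le d,\ n>m].
\]
Each $\zeta_{i,n}$ is an additive polynomial in the $A_{\lambda,n'}$ with $n'\le n$, and each $A_{\lambda,n}$ is an additive polynomial in the $\zeta_{i,n'}$ with $n'\le n$. Moreover, there is a single power of $p$ that kills every nilpotent function on the scheme $\Theta A=0$.

By~(i), $Z$ is the part of the homogeneous spectrum of $H^{\mathrm{ev}}(X')$ where $x\ne0$ and $x_1=\dots=x_{K-1}=0$. Let $H'$ be the degree zero part of $H^*(X')[1/x]$, and let $\bar H$ be its quotient by $x_1/x,\dots,x_{K-1}/x$. Elements of $\bar H$ define functions on $Z$, and those that define the zero function are nilpotent. A point $a$ of $Z$ gives a homomorphism $(1+a)\varphi$ to $G$, and we call $a$ live if this is live. The group $Z$ acts on $V\rtimes E$ by $(v,\epsilon)\mapsto(v+a(\epsilon),\epsilon)$. This defines an automorphism $\tau$ of $X'\times Z$ over $Z$, which descends to each $X'_M\times Z$.

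For an interval $I$ of integers greater than $m$, let $W_I$ be the image of $V$ under the coefficients $(D_\lambda v)_n$, for all $\lambda$ and all $n\in I$. It is a finite quotient of $V$ on which $E$ acts. If $\min I>m+K$, right multiplication by $F$ identifies $W_I$ with $W_{I+1}$. We refer to this as the \emph{shift}.

By~(i), there are classes $\alpha_{\lambda,n}$ of degree zero in $H^*(W_{\{n\}}\rtimes E)[1/x]$ whose value on a cocycle is $A_{\lambda,n}^{p^K}$. We choose them compatibly with the shift.

\begin{lemma}\label{lem-theta}
There are a power $q$ of $p$ and a ring map $\theta\colon k[Z]\to\bar H$ such that $\theta(s)$ defines the function $s^q$, and $\theta(A_{\lambda,n})=\alpha_{\lambda,n}^{q/p^K}$ for all $\lambda$ and $n$.
\end{lemma}

\begin{proof}
The coefficients of $F^n$ in $\Theta A=0$ are additive equations in the $A_{\lambda,n'}$ with $n-K<n'\le n$. They hold for cocycles with values in $W_I$, where $I$ is this range of indices. Raise the scalars to the power $p^K$ and substitute the $\alpha_{\lambda,n'}$. By~(i), the resulting classes on $W_I\rtimes E$ are nilpotent modulo $x_1,\dots,x_{K-1}$. Up to shift there are finitely many of them, so a single power of $p$ kills them all. This gives a semilinear ring map from the coordinate ring of $\Theta A=0$ to $\bar H$. A further power of $p$ makes it factor through $k[Z]$.
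\end{proof}

Choose lifts $z_{i,n}\in H'$ of the $\theta(\zeta_{i,n})$ that are defined on $X'_n$.

\subsection{Polynomial parameters}

We next study the pullback of $L$ to $BE\times Z$ along the universal cocycle. For an intersection $Z_0$ of quasi-compact open subsets $U$ of $Z$, put $\cO_U=R\Gamma(U,\cO)$ and $\cO_{Z_0}=\colim\cO_U$.

\begin{lemma}\label{lem-polynomial}
\begin{enumerate}
\item[(a)] If the origin of $Z$ is live, so is every generization of it.
\item[(b)] If every point of $Z_0$ is live, then $C\sm y\sm\cO_{Z_0}=0$ on $BE\times Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rename the coordinates of $Z$ as $c_1,c_2,\dots$. Let $f$ be an acyclic map on $BE\times Z$. It is defined over $k[c_1,\dots,c_n]$ for some $n$.

For~(a), restrict to the subspace where $c_i=0$ for $i>n$. There $f\sm y$ lies in a homology group of a complex of $k[c_1,\dots,c_n]$-modules with finitely generated homology groups. Since the origin is live, it vanishes after smashing with $S/(c_1^N,\dots,c_n^N)$, for every $N$. By the Artin--Rees lemma and Krull's theorem, it is killed by a polynomial that is nonzero at the origin. So $f\sm y$ vanishes over the local ring of $Z$ at the origin. Now use Lemma~\ref{lem-acyclic}(b).

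For~(b), let $k'=k(c_{n+1},c_{n+2},\dots)$. The object $C\sm y\sm\cO_{Z_0}\otimes k'$ vanishes at every residue field of the Noetherian ring $k'[c_1,\dots,c_n]$. So it is zero~\cite{Nee}. Hence $f\sm y\sm\cO_{Z_0}$ is killed by a nonzero polynomial $s$ in the variables $c_i$ with $i>n$. An infinitesimal translation of these variables preserves both $f$ and $\cO_{Z_0}$. So the same map is killed by every Hasse derivative of $s$, and one of these is a nonzero constant. Again Lemma~\ref{lem-acyclic}(b) completes the proof.
\end{proof}

\subsection{Cutting off the tail}

The following proposition is the key step.

\begin{proposition}\label{prop-cut}
Let $L'$ be a finite localization of $\T(X')$. Suppose that every point of $Z$ at which $L'$ is nonzero is live. Then $C\sm L'\sm y=0$ on $X'$.
\end{proposition}

\begin{proof}
Let $Z_0$ be the set of points at which $L'$ is nonzero. By Lemma~\ref{lem-acyclic}, it suffices to find one number $c$ such that $g^{\sm c}\sm L'\sm y=0$ for all acyclic maps $g$ on $X'$.

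We begin by defining $c$. For $M>m+2K$, let $I=(M,M+K]$ and $I'=(M-K,M+K]$. Put $W=W_{I'}$ and $W^\circ=\ker(W\to W_I)$. If a cocycle with values in $W$ has $A_{\lambda,n}=0$ for all $n\in I'$, it takes values in $W^\circ$. By Lemma~\ref{lem-finite}, the object
\[
w=y\sm S/\bigl(\alpha_{\lambda,n}^{pq/p^K}:n\in I'\bigr)
\]
on $[W/(W\rtimes E)]$ is in the thick ideal generated by the direct image $w'$ of $y$ from $B(W^\circ\rtimes E)$. Let $c$ be the exponent provided by Lemma~\ref{lem-acyclic}(c). All of these data are identified by the shift, so $c$ does not depend on $M$.

Now let $g$ be acyclic, and choose $M>m+2K$ so that $g$ is defined on $X'_M$. Let $V^\circ\subset V$ be the preimage of $W^\circ$. If $v\in V^\circ$, then $v_n=0$ for $n\in I$, so $v$ is the sum of a part with indices at most $M$ and a part with indices greater than $M+K$. Since the $D_\lambda$ have degree less than $K$, this gives an $E$-equivariant splitting
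\[
V^\circ=V^-\times V_{M+K}.
\]
Here $V^-$ is the finite group of those $v$ for which every $D_\lambda v$ has only indices at most $M$. Let $X^-\subset X^\circ\subset X'$ be the stacks obtained by replacing $V$ with $V^-$ and $V^\circ$. The splitting gives a retraction $X^\circ\to X^-$ over $X'_M$.

Write $\kappa_M=S/(z_{i,n}:n\le M)$. The only cocycle with values in $V^-$ on which these classes vanish is zero. By Lemma~\ref{lem-finite}, the object $y\sm\kappa_M$ on $X^-$ is in the thick ideal generated by the direct image of $y$ from $BE$. So Lemma~\ref{lem-polynomial}(b) shows that
\[
\tau^*C\sm y\sm\kappa_M\sm\cO_{Z_0}=0\quad\text{on }X^-\times Z.
\]
By compactness there is a quasi-compact open $U\supseteq Z_0$ such that the map $\tau^*g\sm y\sm\kappa_M\sm\cO_U$ is zero on $X^-\times Z$. This map is defined on $X'_M\times Z$. Using the retraction, we see that it is zero on $X^\circ\times Z$. By base change, $\tau^*g\sm w'\sm\kappa_M\sm\cO_U=0$ on $X'\times Z$. The choice of $c$ now gives
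\[
\tau^*g^{\sm c}\sm w\sm\kappa_M\sm\cO_U=0\quad\text{on }X'\times Z.
\]

Choose $M'\ge M+K$ so that $U$ is defined by coordinates of index at most $M'$. By Lemma~\ref{lem-theta}, for $n\in I'$ the class $\alpha_{\lambda,n}^{q/p^K}$ lies in the ideal generated by the $z_{i,n'}$ with $n'\le M'$ and by $x_1,\dots,x_{K-1}$. So its $p$th power acts as zero on $y\sm\kappa_{M'}$. Hence $y\sm\kappa_{M'}$ is a retract of $w\sm\kappa_{M'}$, and
\[
\tau^*g^{\sm c}\sm y\sm\kappa_{M'}\sm\cO_U=0.
\]

It remains to remove the Koszul factor. Restrict to the subspace of $Z$ with coordinates $\zeta_{i,n}$ for $n\le M'$, and apply $\tau^{-1}$. We get $g^{\sm c}\sm y\sm\kappa'\sm\cO_U=0$, where $\kappa'$ is the Koszul object on classes
\[
z_{i,n}-\zeta_{i,n}^q+\nu_{i,n}.
\]
The $\nu_{i,n}$ are polynomials in the $\zeta$'s whose coefficients are nilpotent in $\bar H$. These coefficients generate an ideal that acts nilpotently on $y$. Let $N$ be the module of maps from a compact object to $y$, and filter it by powers of this ideal. On the filtration quotients, our classes are monic polynomials in separate variables, up to sign. So they form a regular sequence on $N[\zeta]$, and the quotient is the direct sum of copies of $N$ indexed by the monomials with exponents less than $q$. Thus the direct image of $y\sm\kappa'$ on $X'$ is a nonzero finite sum of copies of $y$.

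Write the complement of $U$ as the zero set of polynomials $s_1,\dots,s_r$. Let $u$ be the Koszul object on lifts of the $\theta(s_i)$. On $y\sm\kappa'$, the class $s_i^q$ and the lift of $\theta(s_i)$ differ by a nilpotent. So smashing with $\cO_U$ is the same there as smashing with $S[u^{-1}]$. Taking direct images, we obtain
\[
g^{\sm c}\sm y[u^{-1}]=0\quad\text{on }X'.
\]
Finally, the support $Z\setminus U$ of $y\sm u$ is covered by the supports of compact objects that $L'$ kills. These sets are constructible, so one such object suffices, and the inclusion of supports holds at some finite level. By~(ii), and the filtration in the proof of Lemma~\ref{lem-finite}, we have $L'\sm y\sm u=0$. Hence $g^{\sm c}\sm L'\sm y=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-infinitesimal}]
We first check the hypothesis of Lemma~\ref{lem-live}. Let $\F$ be a point containing $L$, and let $\fp$ be its homogeneous prime. Choose $\varphi$ giving $\fp$. By Lemma~\ref{lem-dead}, $\varphi$ is live. Let $L'$ be localization at $\fp'$.

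Consider the map $\Gm\times Z\to\Hom(E,G)$ sending $(c,a)$ to $\epsilon\mapsto((1+a)\varphi)(c\epsilon)$. It is a homeomorphism onto a closed subset of $\{b\ne0\}$: its image is the preimage of a punctured line at level $m$, the value of $b$ determines $c^{p^K}$, and then $a$ is determined. So $L'$ is nonzero on $Z$ only at generizations of the origin. These are live by Lemma~\ref{lem-polynomial}(a). By Proposition~\ref{prop-cut}, base change and~\eqref{eq-push}, we have $(C\sm S/\fp'_m)_{\fp'}=0$. Lemma~\ref{lem-scalars} gives $(C\sm S/\fp_m)_\fp=0$. Since $S/\fp_m\notin\cP(\F)$, Lemma~\ref{lem-live} applies.

It remains to show that $C\sm L^f=0$. The ring $H^{\mathrm{ev}}(X_m)$ is Noetherian, so it suffices to show that $(C\sm L^f\sm S/\fq)_\fq=0$ for each of its homogeneous primes $\fq$ with $b\notin\fq$. If no prime of $H^{\mathrm{ev}}(X)$ lies over $\fq$, then the ring $\End(S/\fq)_\fq$ lies in no point, and so is zero. Otherwise choose $\varphi$ with $\fp_m=\fq$.

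Every point of $Z$ at which $L^f$ is nonzero is live. For if not, Lemma~\ref{lem-dead}, applied over an algebraic closure of its residue field, gives a compact $L$-acyclic object of some $L^f\T(X)[1/s]$ that is nonzero at that point. This contradicts Lemma~\ref{lem-live}. So Proposition~\ref{prop-cut} applies with $L'=L^f$. By~\eqref{eq-push} and Lemma~\ref{lem-scalars}, now with $H=H_0=H^{\mathrm{ev}}(X_m)$, we get $(C\sm L^f\sm S/\fq)_\fq=0$.
\end{proof}

\section{The telescope conjecture}\label{sec-main}

\subsection{Finite height}

The points of finite height are controlled by the Morava stabilizer groups. The following lemma combines standard results.

\begin{lemma}\label{lem-analytic}
Let $\mathbb S$ be a $p$-adic analytic pro-$p$ group, and $k$ a finite field of characteristic $p$. The stable category of discrete $k[\mathbb S]$-modules satisfies the telescope conjecture.
\end{lemma}

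\begin{proof}
Write $\cO(Y)$ for the continuous $k$-valued functions on $Y$. Let $U\subset\mathbb S$ be an open normal uniform subgroup. Then $k$ has a finite resolution over $U$ by finite sums of copies of $\cO(U)$~\cite{Laz}. Following Serre, apply tensor induction to this resolution. We get a finite resolution of $k$ over $\mathbb S$ by modules over $\cO(Y)$, where $Y=U^{[\mathbb S:U]}$. So $w\sm\cO(Y)=0$ implies $w=0$.

The stabilizers in $Y$ are finite, since $U$ acts freely. The stalks of the $\cO(Y/\mathbb S)$-module $\pi_*(w\sm\cO(Y))$ are the homotopy groups of the restrictions of $w$ to these stabilizers. So restrictions to finite subgroups detect zero objects. By~\cite{BIK}, elementary abelian subgroups suffice, and on each of them $L$ is the finite localization given by a specialization closed set of homogeneous primes. These sets are compatible with inclusion and conjugation.

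By Quillen's theorem~\cite[Section~13]{Qui}, the ring $H^*(\mathbb S)$ is Noetherian, and its spectrum is the colimit of those of the elementary abelian subgroups, along finite maps. So our sets come from a specialization closed set for $\mathbb S$. Let $L'$ be the corresponding finite localization, with fiber $C'$. Then $C\sm L'$ and $C'\sm L$ vanish on every elementary abelian subgroup, so $L=L'$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm-main}
For every prime $p$, every smashing localization of $\stable{BP_*BP}$ is finite.
\end{theorem}

\begin{proof}
We verify the hypothesis of Proposition~\ref{prop-criterion} at a point $\F$ containing $L$. There are three cases.

Suppose first that $BP_*/I_n\in\F$ and $BP_*/I_{n+1}\notin\F$. Take $y=BP_*/I_n$ and $z=BP_*/I_{n+1}$. In $\T[z^{-1}]$, the object $y$ is the algebra $v_n^{-1}BP_*/I_n$. If $n=0$, its modules are graded rational vector spaces, which satisfy the telescope conjecture. If $n>0$, let $R$ be the finite free extension obtained by adjoining $\mathbb F_{p^n}$ and a primitive $(p^n-1)$st root of $v_n$. This is $y$-tame. The Hopf algebroid $v_n^{-1}BP_*BP/I_n$ is weakly equivalent to $\Sigma(n)$~\cite{HovMor}, and weak equivalences preserve stable categories~\cite[Section~5.3]{Hov}. So by~\cite[Section~6.2]{Rav86}, $R$-modules form the stable category of discrete modules over the strict Morava stabilizer group, with coefficients in $\mathbb F_{p^n}$. Apply Lemmas~\ref{lem-analytic} and~\ref{lem-tame}.

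Next suppose that $\F$ contains all $BP_*/I_n$ but not $R_1$. By Proposition~\ref{prop-tame}, the algebra $R_\infty[1/b]$ is $y$-tame in $\T[z^{-1}]$, for suitable $y$ and $z$. Its modules satisfy the telescope conjecture by Theorem~\ref{thm-infinitesimal}. Again Lemma~\ref{lem-tame} applies.

Finally suppose that $R_1\in\F$. Modules over $R_1$ are graded vector spaces, and $L\sm R_1\ne0$, so $C\sm R_1=0$. Take $y=BP_*/p$ and $z=0$, and work with $y$-modules. The fiber $J$ of $y\to R_1$ is concentrated in positive internal degrees. Since $C\sm J\cong C$, the map from $C$ to the unit factors through $J^{\sm N}$ for every $N$. A given compact object has no nonzero maps to $J^{\sm N}$ for large $N$. By Lemma~\ref{lem-acyclic}(b), $C\sm y=0$.
\end{proof}

Since a finite localization determines its compact acyclic objects, the smashing localizations of $\stable{BP_*BP}$ correspond bijectively to the thick subcategories of compact objects that are closed under internal shifts. The theorem also has an integral form.

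\begin{corollary}
Every smashing localization of $\stable{MU_*MU}$ is finite.
\end{corollary}

\begin{proof}
The $p$-localization of this category is $\stable{BP_*BP}$, since Quillen's idempotent gives a weak equivalence of Hopf algebroids. Each $\T_\cP$ is a finite localization of one of these. So Theorem~\ref{thm-main} gives $C\sm S_\cP=0$ for live $\cP$, and Lemma~\ref{lem-live} applies. Using the theorem again, we see that $C\sm L^f$ vanishes after localization at each $p$, and so is zero.
\end{proof}

We end by returning to topology. In Pstr\k{a}gowski's category of $BP$-synthetic spectra~\cite{Pst}, inverting the map $\tau$ gives the category of spectra. The cofiber $C\tau$ is a compact commutative algebra, and its modules form $\stable{BP_*BP}$.

\begin{corollary}
Let $L$ be a smashing localization of $BP$-synthetic spectra. Then $L^f\to L$ is an equivalence modulo $\tau$. Its fiber is therefore an ordinary spectrum.
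\end{corollary}

\begin{proof}
By Theorem~\ref{thm-main}, the object $C\sm C\tau$ is built from compact $L$-acyclic $C\tau$-modules. These are compact as synthetic spectra, so $L^f$ kills them. Thus $\tau$ acts invertibly on the fiber $C\sm L^f$ of $L^f\to L$.
\end{proof}

\end{document}
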